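\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\into}{\rightarrowtail}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fpm}{\mathbb{F}_1^{\pm}}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\sC{\mathsf C}
\def\sD{\mathsf D}
\def\sG{\mathsf G}
\def\sP{\mathsf P}
\def\Gr{\mathbf{Gr}}
\def\Co{\mathbf{Cogr}}
\def\Pl{\mathbf{Pl}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{substuff}{Remark}[equation]
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
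\newtheorem{ex}[equation]{Example}
\newtheorem{construct}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{subrem}[substuff]{Remark}

\begin{document}
\title[Regular matroids and $K$-theory]
{Regular matroids, localization and the $K$-theory of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the higher $K$-theory of regular matroids is rationally
isomorphic to the $K$-theory of the integers, with generators given by the
odd wheels. The proof combines a non-additive localization sequence with
Seymour's decomposition theorem, and also identifies the homology of the
regular matroid complex with graph homology.
\end{abstract}
\maketitle

A set $S$ of elements of a matroid $M$ determines a sequence
$M|S\into M\onto M/S$, and these sequences suffice to define algebraic
$K$-theory. This is done for ordinary matroids in \cite{EJS}, and for
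matroids with coefficients in a perfect idyll in \cite{JSW}.
The group $K_0$ is always $\Z^2$. The higher $K$-groups of matroids contain
the stable homotopy groups of spheres, and Jun, Sistko and Wright ask what
else they contain \cite[Remark 5.6]{JSW}. For ordinary matroids, Wittich
\cite{Wit} has computed $K_1$, and conjectures that there is nothing else.

This paper answers the question, modulo torsion, for the initial idyll
$\Fpm$. Its matroids are the {\it regular} ones, given by totally
unimodular matrices, and we write $\cR$ for their category. We prove in
Theorem \ref{thm:main} that the functor sending a matrix to the lattice
spanned by its columns induces isomorphisms
\[
K_n(\cR)\otimes\Q\ \cong\ K_n(\Z)\otimes\Q,\qquad n>0.
\]
Thus $K_n(\cR)$ has rank one for $n=5,9,13,\dots$, and is torsion for all
other $n>0$. The same holds for graphic, cographic and planar matroids.
We also prove a finer statement, one rank at a time: the deletion complex
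of connected regular matroids has the same homology as its cographic
subcomplex (Theorem \ref{thm:cographic}).

Our starting point is the idea of Coley and Weibel \cite{CW}, building on
\cite{CZ}, of dividing a non-additive category of monoid sets by a Serre
subcategory to get a fibration in $K$-theory. We apply it to the category
$\cM$ of $\Fpm$--sets spanning a real vector space, and the subcategory
$\cC$ of objects of rank zero. The quotient is additive, and the sequence
\[
K(\cC)\to K(\cM)\to K(\R)
\]
allows a cocycle on matroids to detect elements of $K_*(\Z)$.
The filtration by rank then takes the place of the coniveau filtration.
The main new ingredient is a cancellation theorem for the 3--sums in
Seymour's decomposition \cite{Se}. We state it in Section \ref{sec:main}
and prove it in Sections \ref{sec:sides} and \ref{sec:seymour}.

Chain complexes of matroids were introduced in \cite{ABGW}; the regular
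case has been computed in low degrees in \cite{B+} and \cite{BBZ}, and
categories of regular matroids are studied in \cite{Ig}.
Graphs are related to $K(\Z)$ in \cite{BCGP}, and Patzt and Willwacher
\cite[9.4]{PW} give a chain model for $BK(\Z)$ by vector configurations,
which is close to our Sections \ref{sec:local} and \ref{sec:complex}.
Section \ref{sec:reg} adapts Brown's canonical integrals \cite{Br}, and
relies on their evaluation for wheels by Brown and Schnetz \cite{BS}.
Our treatment of abstract graphs is close to \cite{Jo}, \cite{KWZ} and
\cite{Wil}. To our knowledge, neither the rational $K$-theory of regular
matroids nor their homology in arbitrary rank had been determined.
We do not determine the torsion in $K_*(\cR)$.

Sections \ref{sec:conf}--\ref{sec:reg} set up the categories, the
localization sequence, a chain complex and a regulator.
Section \ref{sec:main} deduces the main results from two combinatorial
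theorems, whose proofs occupy the remaining sections.
Our reference for matroids is \cite{Ox}.

\section{Configurations and regular matroids}\label{sec:conf}

We regard $\Fpm$ as the pointed monoid $\{0,1,-1\}$. A finite free
$\Fpm$--set is a finite wedge of copies of $\Fpm$, which we call its
{\it elements}.

\begin{defn}
A {\it configuration} $M$ is a finite free $\Fpm$--set together with an
$\Fpm$--map to a real vector space $V$, whose image spans $V$. Thus each
element $e$ gives a vector $v_e$, defined up to sign. A morphism is a
compatible pair consisting of an $\Fpm$--map and a linear map; it is a
{\it cofibration} if both are injective. We write $\cM$ for this category.
\end{defn}

Pushouts along cofibrations are formed separately on the sets and on the
vector spaces, so $\cM$ is a Waldhausen category, with the isomorphisms as
weak equivalences. Its cofibration sequences are the sequences
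$M|S\into M\onto M/S$, its coproduct is the direct sum, and its
automorphism groups are finite.

Let $\cK$ be a full subcategory of $\cM$, closed under isomorphism,
restriction, contraction and direct sum. The flags of objects of $\cK$
form a simplicial subgroupoid $iS_\bullet\cK$ of Waldhausen's
$iS_\bullet\cM$. Direct sum makes $|iS_\bullet\cK|$ a connected infinite
loop space, and $K_n(\cK)=\pi_{n+1}|iS_\bullet\cK|$.

\begin{defn}
A configuration is {\it regular} if all bases of $V$ chosen from the $v_e$
generate the same lattice $\Lambda(M)$. We write $\cR$ for the full
subcategory of regular configurations.
\end{defn}

Regular configurations are the matroids over $\Fpm$ of \cite{BB}, and
$iS_\bullet\cR$ is the simplicial groupoid defining their $K$-theory in
\cite{JSW}. The functor $\Lambda$ takes cofibration sequences to exact
sequences of lattices, so it induces a map $K(\cR)\to K(\Z)$.

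The underlying matroids of regular configurations are the regular
matroids. These are uniquely representable, both by totally unimodular
matrices and over $\F_2$; see \cite[6.6, 10.1]{Ox}. That is, every
isomorphism of regular matroids lifts to their representations.

\begin{ex}
The edges of a graph $G$ define two regular configurations, one by their
boundaries in $C_0(G;\R)$ and one by their classes in $H^1(G;\R)$.
These give the subcategories $\Gr$ and $\Co$ of {\it graphic} and
{\it cographic} matroids. Their intersection $\Pl$ consists of the matroids
of planar graphs. We write $W_r$ for the matroid of the wheel with $r$
spokes. It is planar and self-dual, of rank $r$, with $2r$ elements.
\end{ex}

\section{The localization sequence}\label{sec:local}

Let $\cC\subset\cR$ be the subcategory of configurations with $V=0$.
Since $M$ is in $\cC$ exactly when $M|S$ and $M/S$ are, it plays the role
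of a Serre subcategory. It is the category of finite free $\Fpm$--sets, so
$K(\cC)\simeq\Sigma^\infty(B\Z/2)_+$ by the Barratt--Priddy--Quillen
theorem. It is also the kernel of the exact functor $M\mapsto V$ from $\cM$
to the category $\cV$ of finite dimensional real vector spaces.

\begin{thm}\label{thm:local}
There is a fibration sequence
\[ K(\cC)\to K(\cM)\to K(\R). \]
In particular, $K_n(\cM)\otimes\Q\cong K_n(\R)\otimes\Q$ for $n>0$.
\end{thm}

\begin{subrem}
We cannot quote the localization theorem of \cite{CW} directly. Two
spanning subsets need not meet in a spanning subset, so the colimits which
define the quotient category there are not filtered here.
We use unions instead to show that the category of representatives of an
object is contractible.
\end{subrem}

\begin{proof}
By \cite[1.5.7]{Wa}, there is a fibration sequence
\[
|iS_\bullet\cC|\to|iS_\bullet\cM|\to|iS_\bullet S_\bullet(\cC\to\cM)|,
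\]
whose base maps to
$|iS_\bullet S_\bullet(0\to\cV)|\simeq|iS_\bullet\cV|$.
Let $\cW_n$ be the category whose objects are those of $S_n\cM$, and whose
maps are the cofibrations with quotient in $S_n\cC$. These are the maps of
flags $M_1\into\cdots\into M_n$ which are isomorphisms on the vector
spaces and injective on the elements of each $M_j/M_{j-1}$.
The groupoid $iS_nS_m(\cC\to\cM)$ is equivalent to the groupoid of strings
of $m$ maps in $\cW_n$, so its realization in the variable $m$ is
equivalent to $B\cW_n$ by \cite[1.6.5]{Wa}. It therefore suffices to show
that $\cW_n\to iS_n\cV$ is a homotopy equivalence.

The target is a groupoid, so the homotopy fiber over a flag $V_*$ is the
category of flags $M_*$ whose spans are identified with $V_*$.
Fix one such flag $N_*$. Let $M_*\cup N_*$ be the flag spanning $V_*$ whose
set of elements is the disjoint union of those of $M_*$ and $N_*$.
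The natural maps $M_*\to M_*\cup N_*\leftarrow N_*$ contract the fiber.

For the last assertion, $K_n(\cC)$ is finite for $n>0$, and
$K(\cC)\to K(\cM)$ is split by the functor forgetting $V$.
\end{proof}

\section{The matroid complex}\label{sec:complex}

\begin{defn}
Let $\cK\subseteq\cM$ be as in Section \ref{sec:conf}. The rational vector
space $\sC_n(\cK)$ is generated by the isomorphism classes of objects $M$
of $\cK$ with $n$ ordered elements $e_1,\dots,e_n$, where a change of
ordering acts by its sign. We set
\[ dM=\sum\nolimits_i(-1)^i\,(M\backslash e_i-M/e_i). \]
Under direct sum, $\sC(\cK)$ is a graded-commutative differential algebra.
\end{defn}

Note that $M=0$ in $\sC(\cK)$ exactly when some automorphism of $M$ is an
odd permutation of its elements. This happens if $M$ is regular and has two
elements in series or in parallel.

\begin{prop}\label{prop:chains}
There is an isomorphism of graded algebras, natural in $\cK$:
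\[ H_*\sC(\cK)\cong H_*(|iS_\bullet\cK|;\Q). \]
\end{prop}

\begin{proof}
Since automorphism groups are finite, the right side is the homology of the
normalized rational chains on $\pi_0(iS_\bullet\cK)$. Send $M$ to the
alternating sum of its $n!$ complete flags. The inner faces cancel in
pairs and the two outer faces give $d$, so this is a chain map. It takes
direct sums to shuffle products.

Filter both complexes by the number of elements. In the associated graded
of the target, an object $M$ with $n$ elements contributes the
$\operatorname{Aut}(M)$--coinvariants of the complex of chains of proper
nonempty subsets of its elements. This is a shift of the reduced chain
complex of the subdivided boundary of a simplex. Its homology is the sign
representation, in degree $n$, spanned by the alternating sum above.
\end{proof}

For the rest of this section, $\cK$ is one of $\Pl$, $\Gr$, $\Co$ and $\cR$.
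By unique representability, we may regard the generators of $\sC(\cK)$ as
matroids. A matroid is uniquely a sum of connected ones, so $\sC(\cK)$ is a
free graded-commutative algebra, and its complex of indecomposables
$\bar\sC(\cK)$ is spanned by the nonempty connected matroids.

\begin{defn}
Filter $\bar\sC(\cK)$ by rank. We write $\sD_r(\cK)$ for the graded piece of
rank $r$. It is spanned by the connected matroids of rank $r$, and its
differential is the alternating sum of those deletions which are connected.
For $r\ge3$, we write $\sD^3_r(\cK)$ for its quotient by the matroids which
are not 3--connected.
\end{defn}

The complexes $\sD_0$ and $\sD_1$ are spanned by a loop and by a coloop,
and $\sD_2=0$, since all other connected regular matroids of rank
$\le2$ have a series or parallel pair.

\begin{ex}\label{ex:wheel}
Deleting an edge of a wheel creates a series pair, and contracting one
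creates a parallel pair. Hence $dW_r=0$ in $\sC(\cK)$.
\end{ex}

\section{A regulator}\label{sec:reg}

Fix $m=4k+1$, with $k\ge1$. Let $M$ be any configuration, with set of
elements $E$, and write the $v_e$ as columns in some basis of $V$.
For $x\in\R_{>0}^E$ the matrix $X=\sum x_ev_ev_e^{t}$ is positive definite,
and the form
\[ \omega_M=\tr\bigl((X^{-1}dX)^m\bigr) \]
does not depend on the basis. If $\alpha$ is a square matrix of 1--forms,
$\pi$ is a constant matrix and $\theta$ is a 1--form, cyclicity of the
trace gives
\begin{equation}\label{eq:trace}
\begin{gathered}
\tr(\alpha^{2j})=0\quad(j>0),\\
\tr\bigl((\alpha+\theta\pi)^m\bigr)=\tr(\alpha^m)+m\,\theta\wedge\tr(\pi\alpha^{m-1}).
\end{gathered}
\end{equation}
Hence $\omega_M$ is closed, and is unchanged when $X$ is multiplied by a
positive function. It therefore descends to $\R_{>0}^E/\R_{>0}$.

This space is the interior of the permutohedron $\Pi_E$, a compact manifold
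with corners. Each ordering $e_1,\dots,e_n$ of $E$ gives a chart with
coordinates $y_j=x_{e_{j+1}}/x_{e_j}$ in $[0,\infty)$. The facet $y_j=0$
is $\Pi_S\times\Pi_{E-S}$, where $S=\{e_1,\dots,e_j\}$.
For graphs, the next two results are due to Brown \cite{Br}, whose method
we follow.

\begin{lem}\label{lem:extend}
The form $\omega_M$ extends smoothly to $\Pi_E$, and its restriction to
the facet $\Pi_S\times\Pi_{E-S}$ is $\omega_{M|S}+\omega_{M/S}$.
\end{lem}

\begin{proof}
Work in the chart of an ordering, with $x_{e_1}=1$. Let $B$ be the basis
of $V$ chosen greedily in this order, and write
$v_e=\sum_{b\in B}a_{be}v_b$; then $a_{be}=0$ if $e$ comes before $b$.
Factor $X$ as $DN$, where $D$ is the diagonal matrix of the $x_b$. The
entries
\[ N_{bb'}=\sum\nolimits_e(x_e/x_b)\,a_{be}a_{b'e} \]
are polynomials in the $y_j$, and $\det N\ge1$ on the chart by the
Cauchy--Binet formula. Now $X^{-1}dX$ is conjugate to
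$\beta=D^{-1}dD+dN\,N^{-1}$, so the only possible poles of $\omega_M$ are
along the divisors $y_j=0$.

Fix $j$ and write $\beta=\alpha+\pi\,dy_j/y_j$, where $\pi$ projects onto
the basis vectors not in $S$, and $\alpha$ has no pole along $y_j=0$.
On $y_j=0$ we have $N_{bb'}=0$ for $b\in S$ and $b'\notin S$. The
restriction of $\alpha$ is therefore block triangular. Up to adding scalar
1--forms, its diagonal blocks are the matrices $\beta$ for $M|S$ and $M/S$.
By \eqref{eq:trace}, $\tr(\pi\alpha^{m-1})$ restricts to zero. Hence
$(dy_j/y_j)\wedge\tr(\pi\alpha^{m-1})$ has no pole along $y_j=0$, and it
restricts to zero there because it is a multiple of $dy_j$.
The remaining term $\tr(\alpha^m)$ restricts to
$\omega_{M|S}+\omega_{M/S}$.
\end{proof}

An ordering of $E$ orients $\Pi_E$, and a change of ordering acts by its
sign. Thus $I(M)=\int_{\Pi_E}\omega_M$ defines a linear map
$\sC_{m+1}(\cM)\to\R$.

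\begin{prop}\label{prop:cocycle}
The map $I$ is a cocycle, and it vanishes on direct sums of two nonempty
configurations.
\end{prop}

\begin{proof}
Let $M$ have $m+2$ elements, and apply Stokes' theorem to $\omega_M$.
For dimension reasons, $\omega_{M|S}$ contributes only if $S=E-e_i$, and
$\omega_{M/S}$ only if $S=\{e_i\}$. These facets are the two ends
$x_{e_i}\to0$ and $x_{e_i}\to\infty$, so they are copies of $\Pi_{E-e_i}$
with opposite orientations, which alternate with $i$. Hence $I(dM)=0$.
Finally $\omega_{M\oplus N}=\omega_M+\omega_N$, and both terms vanish if
$M$ and $N$ have at most $m$ elements.
\end{proof}

We will need the following calculation, which is the main theorem
of~\cite{BS}; the matrix $X$ is the graph Laplacian used there.

\begin{thm}[Brown--Schnetz]\label{thm:BS}
If $r=2k+1$ then
\[ I(W_r)=\pm\, r\binom{2r}{r}\zeta(r)\ne0. \]
\end{thm}

\section{The $K$-theory of regular matroids}\label{sec:main}

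We need two facts about the rank filtration. The first is proved in
Section \ref{sec:graphs}, and the second in Section \ref{sec:seymour}.

\begin{thm}\label{thm:graphs}
For $r\ge3$, the inclusion $\sD_r(\Pl)\to\sD_r(\Gr)$ is a
quasi-isomorphism. The homology is zero if $r$ is even. If $r$ is odd, it
is concentrated in degree $2r$ and has dimension at most one.
\end{thm}

\begin{thm}\label{thm:sums}
For $r\ge3$, the inclusion of $\sD_r(\Gr)+\sD_r(\Co)$ in $\sD_r(\cR)$ is a
quasi-isomorphism.
\end{thm}

The quotient of $\sD_r(\Gr)+\sD_r(\Co)$ by $\sD_r(\Co)$ is
$\sD_r(\Gr)/\sD_r(\Pl)$. Combining the two theorems, we obtain:

\begin{thm}\label{thm:cographic}
The inclusion $\sD_r(\Co)\to\sD_r(\cR)$ is a quasi-isomorphism for all $r$.
\end{thm}

\begin{subrem}
By Proposition \ref{prop:3conn} below, both complexes are quasi-isomorphic
to $\sD^3_r(\Co)$ when $r\ge3$. This is the complex of 3--connected graphs
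of loop order $r$ under edge contraction. Willwacher \cite{Wil} has shown
that it computes Kontsevich's graph homology. By \cite{CGP}, the homology
of regular matroids of rank $r$ is therefore the top weight cohomology of
the moduli space of curves of genus $r$.
\end{subrem}

\begin{thm}\label{thm:main}
Let $\cK$ be one of $\Pl$, $\Gr$, $\Co$ and $\cR$.
Then $H_*(|iS_\bullet\cK|;\Q)$ is the free graded-commutative algebra on a
loop, a coloop and the wheels $W_3,W_5,W_7,\dots$, and
\[ \Lambda_*\colon K_n(\cK)\otimes\Q\to K_n(\Z)\otimes\Q \]
is an isomorphism for all $n>0$.
\end{thm}

\begin{proof}
The rank filtration is finite in each degree. By Theorem \ref{thm:graphs},
the homology of $\bar\sC(\Gr)$ has dimension two in degree $1$, at most one
in each degree $4k+2\ge6$, and zero in all other degrees.
The wheel $W_{2k+1}$ is a cycle by Example \ref{ex:wheel}, and it is not a
boundary in $\bar\sC(\Gr)$ by Proposition \ref{prop:cocycle} and
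Theorem \ref{thm:BS}. So the loop, the coloop and the odd wheels are a
basis of the homology of $\bar\sC(\Gr)$. The same is true for $\Pl$, by
Theorem \ref{thm:graphs}. It is true for $\Co$ because matroid duality
changes $d$ to $-d$, and then for $\cR$ by Theorem \ref{thm:cographic}.

Let $F$ be the free graded-commutative algebra on these cycles, with zero
differential. We have shown that $F\to\sC(\cK)$ is a quasi-isomorphism on
indecomposables. Filtering both free algebras by powers of the augmentation
ideal, we see that it is a quasi-isomorphism. The first assertion now
follows from Proposition \ref{prop:chains}.

The rational homotopy of a connected infinite loop space maps
isomorphically to the indecomposables of its rational homology. Hence for
$n>0$ the group $K_n(\cK)\otimes\Q$ is zero unless $n=4k+1\ge5$. In that
case it is spanned by one element $\xi$, whose Hurewicz image is
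$W_{2k+1}$ plus a sum of products. By Proposition \ref{prop:cocycle} and
Theorem \ref{thm:BS}, the image of $\xi$ in $K_n(\cM)\otimes\Q$ is nonzero.
By Theorem \ref{thm:local}, so is its image in $K_n(\R)\otimes\Q$.
Since $V=\Lambda(M)\otimes\R$, it follows that $\Lambda_*(\xi)\ne0$.
Finally, Borel \cite{Bo} proved that $K_n(\Z)$ has rank one for
$n=4k+1\ge5$, and rank zero for all other $n>0$.
\end{proof}

\begin{subrem}
The loop and the coloop account for $K_0(\cC)$ and $K_0(\Z)$. Thus the
theorem says that
\[ K(\cC)\to K(\cR)\to K(\Z) \]
is rationally a fibration sequence. The proof of Proposition
\ref{prop:chains} applies equally to regular matroids as a subcategory of
the ordinary matroids of \cite{EJS}, and gives the same complex
$\sC(\cR)$. So that category has the same rational $K$-groups.
\end{subrem}

\section{Toggles and 2--sums}\label{sec:toggle}

A family $\cU$ of finite sets of bounded size is {\it convex} if
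$M\subset N\subset M'$ with $M,M'\in\cU$ implies $N\in\cU$. Its chain
complex $\Q\cU$ is generated by the ordered members of $\cU$, up to sign,
graded by cardinality. The differential is the simplicial one, with the
terms not in $\cU$ omitted. We call $\cU$ {\it acyclic} if $\Q\cU$ is.

An element $t$ is a {\it toggle} for $\cU$ if $M\cup t$ and $M-t$ are in
$\cU$ whenever $M$ is. If $f\colon\cU\to\Z$ is bounded and monotone, the
{\it pieces} of $f$ are the connected components of its level sets, where
two members are adjacent if they differ by one element. The pieces are
convex.

\begin{lem}\label{lem:toggle}
Let $\cU$ be a convex family.
\begin{itemize}
\item[(a)] If $\cU$ has a toggle, it is acyclic.
\item[(b)] If all pieces of some $f$ are acyclic, so is $\cU$.
\item[(c)] If $\cU$ is acyclic, and a group $\Gamma$ acts on it with
finite stabilizers, then the complex of coinvariants $(\Q\cU)_\Gamma$ is
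acyclic.
\end{itemize}
\end{lem}

\begin{proof}
In (a), adding $t$ is a contracting homotopy. In (b), the pieces are the
summands of the associated graded of a finite filtration. In (c),
$\Q\cU$ is a bounded acyclic complex of projective $\Q[\Gamma]$--modules.
\end{proof}

We will apply this to three convex families of connected matroids.
Let $r\ge3$, $n=r+1$, and let $\cK$ be one of $\Pl$, $\Gr$, $\Co$ and $\cR$.
\begin{itemize}
\item[(i)] The spanning sets of nonzero vectors in $\F_2^r$ whose matroid
is connected and lies in $\cK$. The coinvariants for $GL_r(\F_2)$ form the
complex $\sD_r(\cK)$.
\item[(ii)] The edge sets of 2--connected simple graphs on $n$ given
vertices.
\item[(iii)] The loopless 2--connected arc systems on a sphere with $n$
marked points.
\end{itemize}
Here an {\it arc system} is a set of distinct isotopy classes of essential
arcs between marked points which can be drawn with disjoint interiors. We
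regard it as a graph on all $n$ marked points. Two parallel arcs in such a
system have marked points on both sides.

In each case, let $\cU'$ consist of the members which are not 3--connected
matroids. Let $\cU''\subset\cU'$ consist of those whose simplification is
a {\it dissected polygon}, that is, an $n$--gon with a set of non-crossing
diagonals. Both define subcomplexes.

\begin{lem}\label{lem:2sums}
In each of the three cases, $\cU'-\cU''$ is acyclic.
\end{lem}

\begin{proof}
We use the canonical tree decomposition of Tutte and Cunningham--Edmonds
\cite[8.3]{Ox}. It writes a connected matroid as the 2--sum of a tree of
circuits, cocircuits and {\it rigid} nodes (3--connected, with at least four
elements), in which no two circuits and no two cocircuits are adjacent.
The sum of $|N|-2$ over all nodes $N$ is $|M|-2$. Let $\rho(M)$ be the sum
over the rigid nodes only.

By a {\it joint} we mean a cocircuit node, or an edge of the tree meeting no
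cocircuit node. In our families, every joint has at least two neighboring
nodes, and so divides $M$ into $b\ge2$ branches. Each joint has
{\it positions} at which an element of its cocircuit is present or can be
added. These are the nonzero vector common to the spans of the branches in
case (i), the pair of vertices common to the branches in case (ii), and the
$b$ arcs between consecutive branches in case (iii).
Call a joint a {\it hinge} unless $b=2$ and both neighbors are circuits.
The members of $\cU'$ with no hinge are exactly those of $\cU''$.

Deleting an element of a circuit node disconnects $M$. Deleting an element
$e$ of a rigid node $N$ lowers $\rho$, since the nodes of $N\backslash e$
contribute at most $|N|-3$. Deleting an element of a cocircuit node can
only shrink or suppress that node, and possibly merge two circuits; it does
not change $\rho$, the hinges, or their positions. Thus $\rho$ is
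monotone, and the positions of the hinges are constant on each piece.

Adding or removing an element at a hinge changes no circuit or rigid node.
In case (i) it preserves $\cK$, which is closed under minors and 2--sums.
Hence any position of a hinge is a toggle for the piece, and
Lemma \ref{lem:toggle} applies.
\end{proof}

A dissected polygon has a series pair, so its matroid is zero in
$\sD_r(\cK)$. Case (i) therefore yields:

\begin{prop}\label{prop:3conn}
For $r\ge3$, $\sD_r(\cK)\to\sD^3_r(\cK)$ is a quasi-isomorphism.
\end{prop}

\section{Graphs and planar graphs}\label{sec:graphs}

Let $n=r+1\ge4$. We write $\sG$ for the coinvariants of family (ii) under
the symmetric group $\Sigma_n$. We write $\sP$ for the coinvariants of
family (iii) under the group $\Gamma$ of isotopy classes of homeomorphisms
of the marked sphere; these may permute the marked points and reverse the
orientation.

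Let $L_j$ be the representation of $\Sigma_j$ on the homology of the
partition lattice. By \cite{St}, it is the sign representation tensored with
the representation induced from a faithful character of a $j$--cycle.
By Frobenius reciprocity, it does not contain the sign representation if
$j\ge2$, nor the trivial one if $j\ge3$.

\begin{lem}\label{lem:G}
The complex $\sG$ is acyclic.
\end{lem}

\begin{proof}
The simplex of all graphs is acyclic. Up to a shift, the homology of family
(ii) is therefore the reduced homology of the complex of graphs which are
not 2--connected. By \cite{BBLSW}, this lies in one degree and has
character $\operatorname{Ind}_{\Sigma_{n-1}}^{\Sigma_n}L_{n-1}-L_n$.
Since $n-1\ge3$, it has no invariants.
\end{proof}

\begin{lem}\label{lem:P}
The complex $\sP$ is acyclic.
\end{lem}

\begin{proof}
First consider the family of all connected arc systems. These index the
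cells of decorated Teichm\"uller space \cite{Pe}, a cell having one positive
coordinate for each arc. So the coinvariants under the
orientation-preserving subgroup of $\Gamma$ compute the rational
Borel--Moore homology of $(M_{0,n}\times\R_{>0}^n)/\Sigma_n$. By Poincar\'e
duality, this is the sign-isotypic part of $H^*(M_{0,n};\Q)$.

The space of $n-1$ distinct points in $\mathbb C$ maps
$\Sigma_{n-1}$--equivariantly to $M_{0,n}$, by a map which has a section.
Its cohomology is a sum, over the partitions of the points, of tensor
products of the $L_j$ of the blocks \cite{OS}. Hence it does not contain
the sign representation, and neither does $H^*(M_{0,n};\Q)$. Thus the
$\Gamma$--coinvariants of the family of connected arc systems are acyclic.

For such a system $G$, let $L(G)$ be the set of loops which belong to $G$
or can be added to it. It is empty exactly when $G$ is in family (iii), and
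it decreases as $G$ increases. It remains to show that the systems with
$L(G)\ne\emptyset$ form an acyclic family. On a piece of the function
$|L(G)|$, the set $L(G)$ is constant. Choose $\ell\in L(G)$ bounding a disk
with as few interior marked points as possible. We claim that $\ell$ is a
toggle. Since $G-\ell$ is connected, it suffices to show that no $\ell'$ in
$L(G-\ell)$ crosses $\ell$.

If one did, $\ell$ and $\ell'$ would be diagonals $c_1c_3$ and $c_2c_4$ of a
face of $G-\ell$, with the corners $c_i$ in cyclic order. Two closed curves
on a sphere cannot meet in a single transverse point, so all four corners
are at the same vertex. The four arcs $c_ic_{i+1}$ are then loops in
$L(G\cup\ell)$, and each disk bounded by $\ell$ contains two of them,
bounding disjoint disks with marked points. This contradicts the choice
of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
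Let $\sG''\subset\sG'\subset\sG$ and $\sP''\subset\sP'\subset\sP$ be the
subcomplexes defined by $\cU''$ and $\cU'$. By Whitney's theorems, a
3--connected graph is determined by its matroid, and has at most one
embedding in the sphere up to homeomorphism. Hence
$\sG/\sG'=\sD_r^3(\Gr)$ and $\sP/\sP'=\sD_r^3(\Pl)$.
Sending an arc to its pair of endpoints is a simplicial map, and induces a
chain map $\sP\to\sG$ respecting these subcomplexes.
By Lemmas \ref{lem:2sums}, \ref{lem:G} and \ref{lem:P}, and
Proposition \ref{prop:3conn}, we have compatible isomorphisms
\[
H_{j+1}\sD_r(\Pl)\cong H_j(\sP''),\qquad
H_{j+1}\sD_r(\Gr)\cong H_j(\sG'').
\]

A dissected polygon has a unique Hamiltonian cycle, and deleting an edge of
that cycle destroys 2--connectivity. So $\sG''$ is the complex of dihedral
coinvariants of the dissections of one fixed $n$--gon. The sets of
non-crossing diagonals form a simplicial sphere, dual to the associahedron,
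whose facets have $n-3$ vertices. Thus the homology of $\sG''$ has
dimension at most one, and lies in degree $2n-3=2r-1$.
If $n$ is odd, a reflection preserves the triangulation by the diagonals at
its fixed vertex, and permutes its $2n-3$ edges by $n-2$ transpositions.
It therefore acts by $-1$ on the fundamental cycle, and $\sG''$ is acyclic.

The complex $\sP''$ has the same description, with the $n$--gon as the
equator, except that each diagonal may be drawn in either hemisphere or in
both, and the group also contains the reflection in the equator.
This replaces each vertex of the simplicial sphere by a 1--simplex, and the
projection back to the sphere is a homotopy equivalence.
Hence $\sP''\to\sG''$ is a quasi-isomorphism.
\end{proof}

\section{Sides of a binary matroid}\label{sec:sides}

From now on a matroid $M$ is binary, and we view its set of elements $E$ as
a family of vectors spanning a vector space over $\F_2$. A {\it line} is a
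subspace of dimension two, and its {\it points} are its three nonzero
vectors. For disjoint subsets $P,Q$ of $E$, set
\[
\kappa(P,Q)=\dim\,\spn P\cap\spn Q,\qquad \lambda(P)=\kappa(P,E-P).
\]
The function $\lambda$ is submodular, is the same for $M$ and its dual $M^*$,
and does not increase on passing to minors. A matroid is 3--connected if
$\lambda(P)\ge\min(2,|P|,|E-P|)$ for all $P$. Our 3--connected matroids have
at least four elements, so they and their duals are simple.
The uncrossing arguments below are modeled on those of \cite{OSW}.

\begin{defn}
A {\it side} of $M$ is a subset $Z$ with $\lambda(Z)=2$. Its {\it line} is
$T_Z=\spn Z\cap\spn{E-Z}$. We write $M[Z]$ for the matroid consisting of $Z$
and three new elements at the points of $T_Z$.

The side $Z$ is {\it graphic} if $M[Z]$ is graphic, and {\it cographic} if
$M^*[Z]$ is graphic. It is {\it planar} if it is both, and {\it tame} if it
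is at least one of the two.
\end{defn}

Giving $M[Z]$ amounts to giving two subspaces $C_0\subset C_1$ of $\F_2^Z$:
the relations among the elements of $Z$, and the projections of all
relations in $M$. For $M^*$ these become $C_1^\perp\subset C_0^\perp$. Thus
$M[Z]$ determines $M^*[Z]$. For $P\subset Z$, both $\lambda(P)$ and $M[P]$
can be computed in $M[Z]$.

If the spans of two matroids meet in a line $T$, and both contain the points
of $T$, we say that their union is obtained by {\it gluing} along $T$.
It is graphic if both are (a clique sum), and regular if both are;
see \cite[11.4]{Ox}. A set of at most six nonzero vectors in $\F_2^3$ is
graphic, while all seven form the Fano matroid, which is not regular.

Each statement below about graphic sides has a dual for cographic sides,
which we use without comment.

\begin{lem}\label{lem:basic}
Let $Z$ be a side of $M$.
\begin{itemize}
\item[(a)] If $N$ is a minor of $M$, and the part $Z'$ of $Z$ in $N$ is a
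side of $N$, then $N[Z']$ is the corresponding minor of $M[Z]$.
In particular $N[Z]=M[Z]$ if $Z'=Z$.
\item[(b)] If $Z$ is graphic and $Z\cup e$ is a side, then $Z\cup e$ is
graphic.
\item[(c)] If $Z$ and $E-Z$ are graphic, then $M$ is graphic.
\end{itemize}
\end{lem}

\begin{proof}
For (a), remove one element at a time. A deletion can only shrink $T_Z$.
Contracting $e$ replaces $T_Z$ by its image modulo $e$. As $\lambda$ does
not drop, $e$ is not a point of $T_Z$, so $\spn Z$ is unaffected if
$e\notin Z$. For (b), $T_{Z\cup e}$ lies in $T_Z+\spn e$, and the two lines
together with $e$ have at most six points. Glue this graphic matroid to
$M[Z]$ along $T_Z$. For (c), glue $M[Z]$ to $M[E-Z]$.
\end{proof}

We will use Tutte's linking theorem in the following form \cite[8.5]{Ox}.
If $P$ and $Q$ are disjoint, there is a minor $N$ on $P\cup Q$ with
$N|P=M|P$ and $N|Q=M|Q$, in which $\lambda(P)$ is the minimum of
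$\lambda_M(Z)$ over $P\subset Z\subset E-Q$.

\begin{lem}\label{lem:link}
Let $Z$ be a side of a 3--connected matroid $M$.
\begin{itemize}
\item[(a)] If $Z$ is independent then $|Z|\le3$. If $|Z|\le3$ then $Z$ is
planar.
\item[(b)] If $Z$ is graphic, so is every side contained in $Z$.
\item[(c)] If $Z$ is dependent, there is a $K\subset Z$ with
$\spn K\cap\spn{E-Z}=0$ such that each point of $T_Z$ is congruent modulo
$\spn K$ to an element of $Z$. In particular $M[E-Z]$ is a minor of $M$.
If $Z$ is independent and $|Z|=3$, the same holds for any two given points
of $T_Z$.
\end{itemize}
\end{lem}

We refer to (c) as {\it contracting $Z$ onto its line}.

\begin{proof}
(a) An independent side has rank two in the simple matroid $M^*$.
A side with two elements lies in its line, so it is graphic; for three
elements use Lemma \ref{lem:basic}(b). The same applies to $M^*$.

(b) Apply the linking theorem to the smaller side and $E-Z$, and then apply
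Lemma \ref{lem:basic}(a) to both sides.

(c) Apply the linking theorem to a circuit $C\subset Z$ and $E-Z$. In the
resulting minor, $T_Z$ is a line in $\spn C=\F_2^C/(1,\dots,1)$.
Its preimage in $\F_2^C$ has dimension three, so it projects isomorphically
onto some three coordinates. Contracting the other elements of $C$ takes
these three to the points of $T_Z$. If $Z$ is independent with three
elements, it is a cocircuit, so it has the form $\{z,z+a,z+b\}$ with
$a,b\in T_Z$. Contracting each of its elements in turn gives the three pairs
of points.
\end{proof}

\begin{defn}
A nonempty set $S$ is {\it solid} if it is a union of circuits and also a
union of cocircuits. The second condition says that $S$ is disjoint from
$\spn{E-S}$.
\end{defn}

\begin{lem}\label{lem:solid}
Let $M$ be 3--connected.
\begin{itemize}
\item[(a)] A set $P$ with $\lambda(P)\le2$ and $|P|\ge3$ cannot meet a solid
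set in exactly one element.
\item[(b)] If $M$ is not graphic, the complement of a maximal graphic side
is solid, and has at least four elements.
\item[(c)] Let $S$ be a solid side with $|E-S|\ge4$, and let $t\in E$ be a
point of $T_S$. Then $M\backslash t$ is 3--connected, and $S$ is a solid
side of it with the same line.
\end{itemize}
\end{lem}

\begin{proof}
(a) If the element is $e$, then $e\in\spn{E-P}$ and $e\notin\spn{P-e}$.
Hence $\lambda(P-e)\le1$, contradicting 3--connectivity.

(b) The complement $Y$ is not graphic by Lemma \ref{lem:basic}(c), so
$|Y|\ge4$. If some $e\in Y$ lay in no circuit of $Y$, or in no cocircuit
contained in $Y$, then $Y-e$ would be a side. By Lemma \ref{lem:basic}(b),
this contradicts maximality.

(c) Put $R=E-S-t$. Since $\lambda(R)\ge2$, we have $\spn R=\spn{E-S}$.
So $t$ lies in both $\spn S$ and $\spn R$, and only 3--connectivity needs
proof. Suppose that $E-t=P\sqcup Q$, with $|P|,|Q|\ge2$ and $\lambda(P)\le1$
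in $M\backslash t$. Then $t$ is in neither $\spn P$ nor $\spn Q$, so $S$
meets both $P$ and $Q$. By (a), applied to $P\cup t$ and $Q\cup t$, it meets
each in at least two elements. We may assume that $|R\cap Q|\ge2$.
Submodularity in $M\backslash t$ gives
$\lambda(S\cap P)+\lambda(R\cap Q)\le3$. Both terms have the same value in
$M$, because $t\in\spn R\cap\spn S$, so both are at least two. This is a
contradiction.
\end{proof}

\begin{lem}\label{lem:guts}
Let $M^+$ and $M^-=M^+\backslash t$ be 3--connected. Let $S$ be a side of
$M^-$ containing a circuit and a cocircuit, and suppose that $t$ is a point
of $T_S$. Then $P\mapsto P\cup t$ is a bijection from the sides of $M^-$
containing $S$ to the sides of $M^+$ containing $S\cup t$. Moreover, $P$ is
graphic (resp., cographic) if and only if $P\cup t$ is.
\end{lem}

\begin{proof}
The first assertion holds because $t\in\spn S$, and the ``if'' part is
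Lemma \ref{lem:basic}(a). For the converse, let $N^\pm$ be either the
$M^\pm$ or their duals, and suppose that $H^-=N^-[P]$ is graphic.
Both $S$ and $S\cup t$ are sides of $N^+$, and they are graphic by Lemmas
\ref{lem:link}(b) and \ref{lem:basic}. Let $Q$ be the complement of $S$ in
$H^-$. Contracting $S$ onto its line shows that $Q$ is a graphic side of
$H^-$. By Lemma \ref{lem:basic}(a), $H^-$ is a minor of $H^+=N^+[P\cup t]$,
and $Q$ is a graphic side of $H^+$. Its complement there is $S\cup t$, so
$H^+$ is graphic by Lemma \ref{lem:basic}(c).
\end{proof}

\begin{lem}\label{lem:three}
Let $M$ be 3--connected and regular, and let $E$ be the disjoint union of
three sides $P,Q,R$. Then $\kappa$ has the same value on all three pairs.
\begin{itemize}
\item[(a)] If $\kappa=0$, and $P,Q$ are dependent, then $P\cup Q$ is not
graphic.
\item[(b)] If $\kappa>0$, $P$ and $Q$ are graphic, and $R$ is dependent,
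then $P\cup Q$ is graphic.
\end{itemize}
\end{lem}

\begin{proof}
We have $\spn P\cap\spn Q=T_P\cap T_Q$. If $p+q\in T_R$, with $p\in\spn P$
and $q\in\spn Q$, then $p\in T_P$ and $q\in T_Q$. So each of the three lines
lies in the sum of the other two. Hence any two of them span the same space
$H$, of dimension $4-\kappa$.

(a) Contracting $P$ and $Q$ onto their lines, we find a minor of
$M[P\cup Q]$ of rank four made of three lines with no point in common.
It is not graphic, since $K_5$ does not have three edge-disjoint triangles.

(b) If $\kappa=2$ the lines coincide, and we glue $M[P]$ to $M[Q]$.
Suppose that $\kappa=1$. If the lines are not concurrent they have six
points in all, and we glue $M[P]$ and $M[Q]$ to this graphic matroid.
Suppose that they meet in a point $p$. If $Q$ has two elements, one of which
is $p$, apply Lemma \ref{lem:basic}(b) twice; similarly for $P$.
Otherwise Lemma \ref{lem:link}(c) lets us contract $P$ and $Q$ so as to get
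the four points other than $p$ on their lines, and contract $R$ onto its
line. These contractions are injective on $H$, so they give a Fano minor,
which is impossible.
\end{proof}

\begin{lem}\label{lem:cross}
Let $M$ be 3--connected, regular and not graphic. Let $Z'$ be a maximal
graphic side and $Z$ a side with solid complement, neither containing the
other. Suppose that $A=Z\cap Z'$ has at least two elements, and meets a
circuit contained in $Z$. Then:
\begin{itemize}
\item[(a)] either $Z\cup Z'=E$, or else $A$ and $B=Z-A$ are sides with
$\kappa(A,B)>0$;
\item[(b)] $Z$ is not a maximal graphic side.
\end{itemize}
\end{lem}

\begin{proof}
If $Z\cup Z'=E$ then $E-Z$ is graphic by Lemma \ref{lem:link}(b), so $Z$ is
not. Assume that $D=E-(Z\cup Z')$ is nonempty, and put $C=Z'-A$.
The sets $C\cup D$ and $B\cup D$ are solid, so $B$, $C$ and $D$ have at
least two elements by Lemma \ref{lem:solid}. Submodularity gives
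$\lambda(A)+\lambda(D)\le4$ and $\lambda(B)+\lambda(C)\le4$, so all four
sets are sides. By Lemma \ref{lem:three},
\[ \kappa(A,B)=\kappa(B,C\cup D)\ge\kappa(B,D). \]
Repeating this around the cycle $A,B,D,C$, we see that $\kappa$ has the same
value on all consecutive pairs.

Suppose that this value is zero. Since $C\cup D$ is a union of circuits,
$C$ is dependent. As $A\cup C$ is graphic, $A$ is independent by Lemma
\ref{lem:three}(a). Then $A$ meets no circuit of $A\cup B$, contrary to
hypothesis. This proves (a).

For (b), suppose that $Z$ is graphic; $C$ is graphic as well.
If $D$ were independent it would be graphic, so $C\cup D$ would be graphic
by Lemma \ref{lem:three}(b), and so would $M$. Hence $D$ is dependent, and
Lemma \ref{lem:three}(b) shows that $Z\cup C$ is a larger graphic side.
\end{proof}

\section{Cancellation of 3--sums}\label{sec:seymour}

Two regular matroids play a special role. The matroid $R_{10}$ consists of
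the vectors of weight three in $\F_2^5$. The matroid $R_{12}$, of rank six,
is obtained by gluing the cographic matroid of $K_{3,3}$ to the graphic
matroid of $K_5-e$, along the triangle disjoint from $e$, and deleting that
triangle. We call the two resulting sets of six elements its {\it halves}.
The following is \cite[9.2, 14.2]{Se} together with the splitter property of
$R_{10}$ \cite[7.4]{Se}; for this formulation see \cite[11.3]{Tr}.

\begin{thm}[Seymour]\label{thm:Seymour}
A 3--connected regular matroid which is neither graphic nor cographic is
isomorphic to $R_{10}$ or has $R_{12}$ as a minor. In the second case,
the partition of this minor into its halves extends to a partition of the
matroid into two sides.
\end{thm}

\begin{subrem}\label{rem:halves}
Neither of these sides is planar. By Lemma \ref{lem:basic}(a), it suffices
to check this in $R_{12}$. The first half is not graphic, by construction.
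The second is a union of two 3--element cocircuits $P,Q$ with
$\kappa(P,Q)=2$. The values of $\kappa(P,Q)$ in a matroid and its dual add
up to $\lambda(P)+\lambda(Q)-\lambda(P\cup Q)$, which is $2$ here. So the
second half is not cographic, by Lemma \ref{lem:three}(a).
\end{subrem}

We say that a matroid is {\it mixed} if it is 3--connected and regular, has
rank at least six, and is neither graphic nor cographic.

\begin{construct}\label{cap}
Let $Z$ be a side of a 3--connected regular matroid $M$, such that $Z$ and
$E-Z$ have at least four elements. Let $O$ be the graphic matroid of the
octahedron. Identify a face of $O$ with the points of $T_Z$, and write
$\Omega$ for the other nine edges. Gluing $O$ to $M[Z]$, we obtain two sets
of vectors:
\[ N=Z\cup O,\qquad \widehat M=Z\cup\Omega. \]
Both are regular, by Lemma \ref{lem:link}(c), and
$N[Z]=\widehat M[Z]=M[Z]$. In both, $\Omega$ is a solid side. It is planar,
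as we see by applying Lemma \ref{lem:link}(c) and its dual to the planar
graph made of two octahedra with a common face. By the same lemma, $N$ and
$\widehat M$ are not graphic (resp., cographic) if $Z$ is not.

Both are also 3--connected. Indeed, a simple matroid is 3--connected unless
it is covered by two proper subspaces $P,Q$ with $\dim P\cap Q\le1$. If $N$
were so covered then $O$, being 3--connected, would lie in one of them, say
$Q$. Then $P\cap\spn Z$ and $(Q\cap\spn Z)+\spn{E-Z}$ would cover $M$ in the
same way. So $N$ is 3--connected, and so is $\widehat M$ by
Lemma \ref{lem:solid}(c).
\end{construct}

\begin{lem}\label{lem:leaf}
Every mixed matroid has a maximal tame side which is not planar.
\end{lem}

\begin{proof}
By Lemma \ref{lem:link}(b), it suffices to find a tame side which is not
planar. Let $Z$ be a minimal non-planar side inside one of the two sides
given by Theorem \ref{thm:Seymour}. Suppose that $Z$ is not tame. Then the
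matroid $N$ of Construction \ref{cap} is mixed, so it is partitioned into
non-planar sides $P$ and $Q$.

The octahedron is a 4--connected graph, so $O$ is not covered by two proper
subspaces of its span meeting in dimension $\le2$; see \cite[8.6]{Ox}.
Thus we may assume that $O\subset\spn Q$. The set $P_0=P-\spn Q$ contains a
cocircuit, because $P$ has rank at least three. So it is a side, and $P$ is
obtained from it by adding points of its line. By Lemma \ref{lem:basic}(b),
$P_0$ is not planar. Since $P_0\subset Z$, minimality gives $P_0=Z$. Then
$Q$ lies in the planar side $O$, a contradiction.
\end{proof}

\begin{defn}\label{def:core}
Let $Z$ be a maximal tame side of a mixed matroid $M$. If $Z$ is cographic
but not graphic, then $\widehat M$ is not graphic. By Lemmas
\ref{lem:solid}(b) and \ref{lem:cross}(b), it has a unique maximal graphic
side $\Omega^\sharp$ containing $\Omega$. If $Z$ is graphic but not
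cographic, we define $\Omega^\sharp$ dually, using cographic sides.
The {\it core} of $Z$ is the complement $S$ of $\Omega^\sharp$ in
$\widehat M$. It is contained in $Z$, and it is a solid side of
$\widehat M$, hence of $M$.
\end{defn}

\begin{lem}\label{lem:disjoint}
The core $S$ of $Z$ is disjoint from every other maximal tame side $Z'$ of
$M$ with $|Z'|\ge3$.
\end{lem}

\begin{proof}
Dualizing $M$ and $\widehat M$ if necessary, we may assume that $Z'$ is
graphic. Suppose that it meets $S$. By Lemma \ref{lem:solid}, the hypotheses
of Lemma \ref{lem:cross} hold. Part (b) of that lemma shows that $Z$ is not
graphic, so $\Omega^\sharp$ is defined using graphic sides. Put $A=Z\cap Z'$
and $B=Z-A$. We will show that $A\cup\Omega$ is a graphic side of
$\widehat M$. Then $A\subset\Omega^\sharp$, which is a contradiction.

If $Z\cup Z'=E$, then $B$ is the side complementary to $Z'$. In the graphic
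matroid $M[Z']$, contract $E-Z$ onto its line. This shows that $A$, together
with the points of $T_B$ and $T_Z$, is graphic. Gluing on
$\widehat M[\Omega]$ along $T_Z$, we see that $A\cup\Omega$ is graphic.

Otherwise $A$ and $B$ are sides with $\kappa(A,B)>0$, and $A$ is graphic.
If $B$ were independent it would be graphic, and so would $Z$ by Lemma
\ref{lem:three}(b). Thus $B$ is dependent, and Lemma \ref{lem:three}(b)
applies to the sides $A$, $\Omega$, $B$ of $\widehat M$.
\end{proof}

For a mixed matroid $M$, let $\Phi(M)$ be the set of subspaces which are
contained in the span of a tame side of rank at least three. By Lemma
\ref{lem:solid}(b), $U\mapsto M\cap U$ is a bijection from the maximal
members of $\Phi(M)$ to the maximal tame sides of rank at least three.
The {\it type} of a side records whether it is graphic, and whether it is
cographic.

\begin{prop}\label{prop:toggle}
Let $M$, $Z$ and $S$ be as in Definition \ref{def:core}, and let $t$ be a
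point of $T_S$. Set $M^+=M\cup t$ and $M^-=M-t$. Then both are mixed, and
$\Phi(M^+)=\Phi(M^-)$. For each maximal member $U$ of this set,
$M^+\cap U$ and $M^-\cap U$ have the same type. For $U=\spn Z$, both have
core $S$.
\end{prop}

\begin{proof}
Both matroids are 3--connected, by Lemma \ref{lem:solid}(c). The complement
$R$ of $S$ in $M^-$ contains the solid set $E-Z$. By Lemma
\ref{lem:link}(c), $M^-[S]$ and $M^-[R]$ are regular, and gluing them shows
that $M^+$ is regular. If $M^-$ were graphic then $S$ and $R$ would be
graphic sides, and $M^+$ would be graphic by Lemma \ref{lem:basic}. The same
argument applies to the duals. Hence both matroids are mixed.

By Lemma \ref{lem:guts}, $Z-t$ and $Z\cup t$ are maximal tame sides of $M^-$
and $M^+$, of the same type. The same lemma, applied to $\widehat M^\pm$ and
the side $\Omega^\sharp-t$, shows that both have core $S$.

Let $Z'$ be any other maximal tame side of $M^-$, of rank at least three.
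By Lemma \ref{lem:disjoint} it is disjoint from $S$, so $t$ lies in the span
of its complement. Thus $Z'$ is a side of $M^+$ of the same type, and so is
$Z'\cup t$ if $t\in\spn{Z'}$. This gives $\Phi(M^-)\subset\Phi(M^+)$.
The reverse inclusion is a case of the following remark.
\end{proof}

\begin{subrem}\label{rem:restrict}
Let $M\subset M'$ be 3--connected, with the same span. Let $Z'$ be a side of
$M'$ such that $Z'$ and its complement have rank at least three.
Then neither of them spans, so each contains a cocircuit of $M$. Hence
$\lambda(Z'\cap M)\ge2$ in $M$. This forces $Z'\cap M$ to be a side with the
same span and the same line as $Z'$. By Lemma \ref{lem:basic}(a), it is
graphic or cographic if $Z'$ is. In particular, $\Phi(M')\subset\Phi(M)$ if
both matroids are mixed.
\end{subrem}

\begin{thm}\label{thm:mixed}
The family $\cU$ of mixed spanning subsets of $\F_2^r$ is acyclic.
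\end{thm}

\begin{proof}
The family is convex. We cut it into pieces three times, using Remark
\ref{rem:restrict} each time for monotonicity.

First take a piece of the function $|\Phi(M)|$. On it, $\Phi(M)$ is
constant, and so is the line of $M\cap U$ for each maximal member $U$.

Within this, take a piece of the function which counts the graphic sides
$M\cap U$ plus the cographic sides $M\cap U$. On it, all their types are
constant. By Lemma \ref{lem:leaf}, we can fix a $U$ for which $Z=M\cap U$ is
not planar. Since $T_Z$ is constant, we can use the same copy of $\Omega$ to
form all the $\widehat M$.

Within this, take a piece of the function $\dim\spn{\Omega^\sharp}$.
On it, the span of $\Omega^\sharp$ is constant, and so is its line, which is
the line $T_S$ of the core. Fix a point $t$ of this line. By Proposition
\ref{prop:toggle}, adding or removing $t$ changes none of the three
functions, so $t$ is a toggle for the piece. The theorem follows from
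Lemma \ref{lem:toggle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
The intersection of $\sD_r(\Gr)$ and $\sD_r(\Co)$ is $\sD_r(\Pl)$, and
similarly for $\sD_r^3$. By Proposition \ref{prop:3conn}, applied to all
four classes, it suffices to show that the quotient of $\sD^3_r(\cR)$ by
$\sD^3_r(\Gr)+\sD^3_r(\Co)$ is acyclic. For $r\ge6$, this quotient is the
complex of $GL_r(\F_2)$--coinvariants of $\Q\cU$, so it is acyclic by
Theorem \ref{thm:mixed} and Lemma \ref{lem:toggle}(c). For $r\le5$, its only
possible generator is $R_{10}$, by Theorem \ref{thm:Seymour}. Exchanging two
coordinates of $\F_2^5$ permutes the elements of $R_{10}$ by three
transpositions, so this generator is zero.
\end{proof}

\end{document}
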